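\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{question}{Question}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{fact}[lem]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\newcommand{\ch}{\mathrm{CH}}
\newcommand{\zfc}{\mathrm{ZFC}}
\newcommand{\oone}{{\omega_1}}
\newcommand{\pstarc}{(\star_c)_{\omega_1}}
\newcommand{\res}{\mathbin{\upharpoonright}}
\newcommand{\G}{\mathbf G}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\E}{\mathcal E}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\Sc}{\mathcal S}
\newcommand{\U}{\mathcal U}
\newcommand{\Y}{\mathcal Y}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\hit}{ht}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\acc}{acc}
\setlist{leftmargin=*,itemsep=1pt}

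\begin{document}

\title{A strong antidiamond principle at the boundary of CH}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 03E35; Secondary 03E05, 03E50, 03E57}
\keywords{$P$-ideal dichotomy, continuum hypothesis, forcing axiom, iterated forcing}

\begin{abstract}
The principle $\pstarc$ asserts that each $P$-ideal on $\oone$ locally contains
a club or is orthogonal to a stationary set. We force it over an arbitrary model
of $\ch$, adding no reals and leaving cardinal arithmetic unchanged, and we derive
it from a forcing axiom compatible with $\ch$. We also show where its compatibility
with $\ch$ ends: there is a $\Pi_2$ sentence, which can be forced together with $\ch$,
whose conjunction with $\pstarc$ refutes $\ch$. This confirms an expectation of
Hirschorn, and answers a question of Shelah and Woodin without large cardinals.
\end{abstract}

\maketitle

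\section{Introduction}

Given large cardinals, two $\Pi_2$ sentences about $(H_{\aleph_2},\in,\mathrm{NS})$
that can be forced separately can be forced together~\cite{W}. Shelah and Woodin
asked what happens if $\ch$ is required to hold.

\begin{question}\label{q}
Are there two such sentences, each of which can be forced together with $\ch$,
whose conjunction refutes $\ch$?
\end{question}

Asper\'o, Larson and Moore~\cite{ALM} gave a positive answer. Their conjunction
even implies $2^{\aleph_0}=2^{\aleph_1}$, but one of their sentences is forced from an
inaccessible limit of measurable cardinals. Earlier, Hirschorn~\cite{H} had proposed
a natural candidate for one of the two sentences. It is Eisworth's club version of the
$P$-ideal dichotomy of Abraham and Todor\v cevi\'c~\cite{AT}.

\begin{itemize}[label=$\pstarc$]
\item For every $P$-ideal $I$ on $\oone$, either
\begin{enumerate}
\item some club subset of $\oone$ is locally in $I$, or
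\item some stationary subset of $\oone$ is orthogonal to $I$.
\end{enumerate}
\end{itemize}

In the original dichotomy $(*)_\oone$ the alternatives are an uncountable set locally
in $I$ and a cover of $\oone$ by countably many sets orthogonal to $I$.

The main theorem of~\cite{H}, addressing \cite[Question~2.17]{S666}, states that $\pstarc$
is consistent with $\ch$. Its model satisfies $2^{\aleph_1}=\aleph_2$.
Hirschorn saw serious obstacles to deriving the principle from a forcing axiom
compatible with $\ch$, and he expected it to be strong enough for Question~\ref{q}.
We strengthen his theorem and settle both points.

\begin{thm}\label{main}
Assume $\ch$. There is a proper, weakly homogeneous, $\aleph_2$-cc forcing notion
that adds no reals, preserves the value of $2^\kappa$ for every $\kappa$, and forces
$\pstarc$ and $(*)_\oone$. In particular, $\pstarc+\ch$ is consistent with
$2^{\aleph_1}$ being arbitrarily large.
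\end{thm}

The class of \emph{pliable} forcing notions is introduced in Definition~\ref{d:pliable}.
Let $\mathrm{FA}^+$ state that for every ordinal definable pliable $Q$, every $\aleph_1$
dense subsets of $Q$ and every $Q$-name for a stationary subset of $\oone$, some filter
meets the dense sets and interprets the name as a stationary set.

\begin{thm}\label{axiom}
$\mathrm{FA}^+$ implies $\pstarc$, and $\mathrm{FA}^++\ch$ is consistent relative to
a supercompact cardinal.
\end{thm}

Let $\phi$ be the following consequence of $\pstarc$: every $\aleph_1$-generated
$P$-ideal on $\oone$ has a club locally in it or an uncountable set orthogonal to it.
This is a $\Pi_2$ sentence over $(H_{\aleph_2},\in)$. Write $\mathrm{DCFA}$ for Shelah's
forcing axiom for ${<}\oone$-proper $\mathbb D$-complete forcing notions.

\begin{thm}\label{sharp}
There is a $\Pi_2$ sentence $\psi$ over $(H_{\aleph_2},\in)$ such that
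\begin{enumerate}[label=\textup{(\alph*)}]
\item $\mathrm{DCFA}$ implies $\psi$;
\item $\psi+\ch$ can be forced over every model of $\zfc$;
\item $\phi\land\psi$ refutes $\ch$.
\end{enumerate}
\end{thm}

\begin{cor}
The pair $\pstarc$, $\psi$ answers Question~\ref{q} positively in $\zfc$, and so does the
pair $\phi$, $\psi$, which does not mention $\mathrm{NS}$. Moreover, $\mathrm{DCFA}+\ch$
refutes $\pstarc$.
\end{cor}

The last assertion contrasts with the facts that $\mathrm{DCFA}+\ch$ implies
$(*)_\oone$ \cite{AT}, and that the iterands behind $\mathrm{DCFA}$ can be mixed with
the destruction of club guessing without adding reals~\cite{GS}.

Let us describe the difficulties and the sources of our methods. The obstacle to
Theorem~\ref{main} is that two generic filters may interpret one name as orthogonal
ideals, and the clubs shot through these ideals are then essentially disjoint.
From~\cite{H} we take the idea of shooting a club only when a stationary
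orthogonal set cannot be forced instead. We treat all $P$-ideals at once, by a single
definable homogeneous forcing notion with promises in the style of
\cite[Ch.~V, \S6]{S} and \cite{AT,H}. A generic extension by its iteration then contains
many generic filters, whose clubs must meet. Section~\ref{s:iter} turns this
into an iteration theorem. The tree of generic filters used at limit stages is
adapted from \cite[Ch.~XVIII, \S2]{S} and~\cite{GS}.

Our proofs use no result of~\cite{H}, and there is a reason for this.
Section~4.2 of its arXiv version asserts that under $\ch$ the product
$\mathcal R(\mathcal H)\times\mathcal R(\mathcal I)$ of two of its forcing notions is
always proper. This fails for the orthogonal pair described in its introduction. A common
large ordinal can be added to any two conditions, so the intersection of the two generic
sets is cofinal in $\omega_1^V$, while its proper initial segments are finite.

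Theorem~\ref{sharp} owes its plan to Moore~\cite{M}, who refuted the forcing axiom for
completely proper forcing under $\ch$. We borrow two ideas from him. One is a tree that can be
given a branch by proper forcing as long as it has none. The other, which goes back to
\cite[Ch.~XVIII, \S1]{S}, is a sequence of $\omega^2$ clubs that reconstructs itself.
Branches through Moore's trees contradict $\ch$ on their own. Our task is to divide that
contradiction into two halves, each compatible with $\ch$. In our trees only the
classes of a countable colouring of a club are constrained, which permits
${<}\oone$-properness, and $\phi$ then supplies the missing club.

We make no claim about the versions of $(\star_c)$ at cofinalities above $\oone$.

\subsection{Terminology}

A \emph{$P$-ideal} on a set is an ideal of countable subsets that contains the finite
sets and is $\sigma$-directed under almost inclusion $\subseteq^*$. A set is \emph{locally in} $I$
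if all its countable subsets are in $I$, and \emph{orthogonal} to $I$ if it has finite
intersection with each member of $I$. We write $\acc(C)$ for the set of limit points of a club $C$.

We write $q\le p$ when $q$ extends $p$. A \emph{cone} is the set of extensions of
a condition. Iterations have countable support and carry the separative order.
If $M\prec H_\theta$ is countable and $P\in M$, an \emph{$M$-generic filter} is a
filter on $P\cap M$ meeting all dense sets in $M$. A lower bound of one is \emph{completely
generic} for $M$. Put $\delta_M=M\cap\oone$. A proper forcing that adds no reals adds
no countable subsets of the ground model.

A \emph{model for $Q$} is a countable $M\prec H_{\theta(Q)}$ with $Q\in M$, where $\theta(Q)$ is the
least regular $\theta$ such that the power set of the transitive closure of $Q$ is in $H_\theta$.
The parameters defining a particular $Q$ count as part of $Q$. Submodels of a larger
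$H_\theta$ are tacitly intersected with $H_{\theta(Q)}$. Recall three properties of $Q$.
\begin{itemize}
\item $Q$ is \emph{${<}\oone$-proper} if for every continuous chain $(M_j)_{j\le\alpha}$ of
models for $Q$, with $\alpha<\oone$, $j\in M_j$ and $(M_i)_{i\le j}\in M_{j+1}$, each
$p\in Q\cap M_0$ has an extension generic for all $M_j$.
\item $Q$ is \emph{$\mathbb D$-complete} (for a simple countably complete system) if there is a
formula $\Psi$ with the following property. Given a model $M$ for $Q$, $p\in Q\cap M$ and $X\subseteq M$,
let $\mathcal G_X$ be the set of $M$-generic $g\ni p$ with $(M,\in,g,X)\models\Psi(Q,p)$.
Then any countably many $\mathcal G_X$ have a common member, and for some $X$ each member of
$\mathcal G_X$ has a lower bound.
\item $Q$ has the \emph{properness isomorphism condition} (pic) if, whenever
$h:M_1\to M_2$ is an isomorphism of models for $Q$ fixing $M_1\cap M_2$ pointwise, each
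$p\in Q\cap M_1$ has a common extension with $h(p)$ that is generic for both models and forces
$\dot G\cap M_2=h[\dot G\cap M_1]$.
\end{itemize}
We quote three theorems of Shelah; see also \cite{A} and \cite[\S1]{GS}.

\begin{fact}[{\cite[Ch.~III, \S3]{S}}]\label{f:ext}
Let a countable $N\prec H_\chi$, with $\chi$ large, contain an iteration of proper forcing notions
and stages $\xi\le\eta$. Suppose that $q$ is $(N,P_\xi)$-generic and forces $\dot p\in P_\eta\cap N$ and
$\dot p\res\xi\in\dot G_\xi$. Then some $(N,P_\eta)$-generic $q'$ with $q'\res\xi=q$ forces
$\dot p\in\dot G_\eta$.
\end{fact}

\begin{fact}[{\cite[Ch.~V, 7.1]{S}}]\label{f:nnr}
An iteration of ${<}\oone$-proper $\mathbb D$-complete forcing notions adds no reals.
\end{fact}

\begin{fact}[{\cite[Ch.~VIII, 2.4]{S}}]\label{f:pic}
Under $\ch$, an iteration of length at most $\omega_2$ of forcing notions with the pic has the
$\aleph_2$-cc.
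\end{fact}

\section{Invariant Iterations}\label{s:iter}

\begin{defn}
Let $N$ be a model for $Q$. An \emph{offer} in $N$ is a pair $(r,\vec L)$, where
$L_0\in L_1\in\cdots$ are models for $Q$, each an element of $N$, and $r\in Q\cap N$ is
completely generic for every $L_j$. A condition $q$ \emph{accepts} the offer if for some $j$
there is an isomorphism $\pi\in L_j$ between two cones of $Q$ such that $r\in\dom\pi$ and
\[
q\le\pi(u)\quad\text{for all }u\in L_{j+1}\cap\dom\pi\text{ with }r\le u.
\]
\end{defn}

Thus $q$ reproduces, up to an isomorphism, the filter that $r$ induces on one of the models.

\begin{defn}\label{d:pliable}
$Q$ is \emph{pliable} if the following hold.
\begin{enumerate}[label=(P\arabic*)]
\item $Q$ is weakly homogeneous: for all $p,q$, some automorphism moves $p$ to a condition
compatible with $q$.
\item If $h_l:M\to M_l$ ($l=1,\dots,k$) are isomorphisms of models for $Q$ with $h_l(Q)=Q$, then
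each $p\in Q\cap M$ lies in an $M$-generic filter $g$ such that every $h_l[g]$ has a lower bound.
\item Let $(r^k,\vec L^k)$, $k<\omega$, be offers in a model $N$ for $Q$, such that each element of $N$ lies
in all but finitely many $L^k_0$. Then each $p\in Q\cap N$ has an $(N,Q)$-generic extension accepting
infinitely many of them.
\end{enumerate}
\end{defn}

By (P2), a pliable $Q$ is proper, and countably many dense open subsets of $Q$ have dense
intersection. An iteration $(P_\xi,\dot Q_\xi)$ is \emph{invariant} if a fixed formula with parameters
in $V$ defines $\dot Q_\xi[G]$ from $\xi$ in $V[G]$, for all $\xi$ and all generic $G\subseteq P_\xi$.

\begin{thm}\label{iteration}
An invariant iteration of pliable forcing notions adds no reals.
\end{thm}

For the rest of this section fix such an iteration, and regular cardinals $\mu<\theta<\chi$,
each sufficiently large relative to the iteration and to the preceding ones.

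\subsection{Conjugate filters}

Generic filters $G,G'\subseteq P_\xi$ are \emph{conjugate} if $V[G]=V[G']$. In that case
$\dot Q_\xi[G]=\dot Q_\xi[G']$. A \emph{conjugation at $\xi$} is a $P_\xi$-name forced to be a filter
conjugate to $\dot G_\xi$; we regard $\xi$ as part of it.

\begin{lem}\label{l:conj}
Each $P_\beta$ is weakly homogeneous. If $H\subseteq P_\beta$ is generic, $G'$ is conjugate to
$H\res\alpha$, and $p\in P_\beta$ satisfies $p\res\alpha\in G'$, then $H$ has a conjugate $H'$ with
$H'\res\alpha=G'$ and $p\in H'$.
\end{lem}

\begin{proof}
By the factor lemma for proper iterations, both $P_\beta/G'$ and $P_\beta/(H\res\alpha)$ are
equivalent in $V[G']$ to the iteration $R$ that the formula defines on $[\alpha,\beta)$.
The usual argument (cf.~\cite{DF}) shows that $R$ is weakly homogeneous. Given two conditions, build an
automorphism coordinate by coordinate. The part already built fixes the next iterand, since that
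iterand is definable. Continue with a name for an automorphism supplied by (P1), taking the identity
outside the two supports. Consequently, in any extension by $R$, each condition lies in a generic
filter generating that same extension.
\end{proof}

We prove the following statement by induction on $\beta$. Its case $\alpha=0$ shows that $P_\beta$
adds no reals.

\begin{itemize}[label=$(\mathrm C_\beta)$]
\item Let $M\prec H_\mu$ be countable and contain the iteration and $\alpha\le\beta$.
Let $G^1,\dots,G^k\subseteq P_\alpha$ be conjugate generic filters whose traces on $M$ all equal one
$M$-generic filter $g$. Let $p\in P_\beta\cap M$ with $p\res\alpha\in g$. Then in $V$ there is an
$M$-generic $g'\subseteq P_\beta$ containing $p$ which has, for each $l$, a lower bound $q^l$ with
$q^l\res\alpha\in G^l$.
\end{itemize}

Necessarily $g'\res\alpha=g$. The case $\alpha=\beta$ is trivial once $P_\beta$ is known to add no
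reals, so we assume $\alpha<\beta$.

\begin{lem}\label{l:succ}
$(\mathrm C_\xi)$ implies $(\mathrm C_{\xi+1})$.
\end{lem}

\begin{proof}
Apply $(\mathrm C_\xi)$ to $p\res\xi$, obtaining $g'$ and the $q^l$. Force over $V[G^1]$ and use
Lemma~\ref{l:conj} to get conjugate generic filters $H^l\subseteq P_\xi$ extending $G^l$ and
containing $q^l$. They all have trace $g'$ on $M$. So in their common extension the maps
$\tau[H^1]\mapsto\tau[H^l]$ are isomorphisms $M[H^1]\to M[H^l]$, and they fix
$Q=\dot Q_\xi[H^1]$. Apply (P2) to these maps and $p(\xi)[H^1]$, obtaining a filter $f$. Then
\[
g''=\{u\in P_{\xi+1}\cap M: u\res\xi\in g',\ u(\xi)[H^1]\in f\}
\]
is $M$-generic, and it is in $V$ because $P_\xi$ adds no reals. For each $l$ it has a lower bound whose
restriction to $\xi$ lies in $H^l$.
\end{proof}

\subsection{Blocks}\label{s:blocks}

In this subsection $\beta$ is a limit ordinal, and no $P_\eta$ with $\eta<\beta$ adds reals.
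Fix a countable $N\prec H_\chi$ containing the iteration, $\beta$, $\mu$ and $\theta$, and an $N$-generic
filter $\G$ on $P_\beta$. We do not assume that $\G$ has a lower bound.

Let $\E$ be the set of countable $L\prec H_\theta$ in $N$ that contain the iteration, $\beta$ and
$\mu$, and for which $\G\cap L$ is $L$-generic. For a conjugation $\tau\in N$ at $\xi<\beta$ put
\[
\tau[\G]=\{u\in P_\xi\cap N: r\res\xi\Vdash u\in\tau\text{ for some }r\in\G\}.
\]
This filter is generic over $N$ and over each $L\in\E$ containing $\tau$. Since $P_\xi$ adds no
countable sets, the conditions deciding $\dot G_\xi\cap L$ are dense. Hence
\begin{equation}\label{e:bound}
\text{if $\tau\in L^-\in L^+$ and $L^\pm\in\E$, then $\tau[\G]\cap L^+$ contains a lower bound of
$\tau[\G]\cap L^-$.}
\end{equation}

\begin{defn}
A \emph{block} is a nonempty subset of $\E$ well-ordered by $\in$. A family $\Y$ of blocks is \emph{large}
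if it is closed under taking nonempty intervals and, for all $n<\omega$ and $z\in N\cap H_\theta$, has a
member $B$ of order type $\omega^n$ with $z\in\min B$.

An $N$-generic filter $K$ on $P_\xi$ \emph{follows $\G$ on $B$} if there is a conjugation
$\tau\in\min B$ at $\xi$ with $K\cap L=\tau[\G]\cap L$ for all $L\in B$. Let $\Y(K)$ be the set of $B\in\Y$ on
which $K$ follows $\G$.
\end{defn}

If $\Y$ is closed under nonempty intervals then so is $\Y(K)$. The family of all blocks is large.
Indeed, by properness $N[\G]$ satisfies that each countable subset of the ground model $H_\theta$ is
included in a member of $\E$, so the required chains can be built there.

\begin{lem}\label{l:ext}
Let $\Y$ be large and $\xi\le\eta$ in $N\cap\beta$. Suppose that $q$ is $(N,P_\xi)$-generic and forces that
$\Y(\dot G_\xi\cap N)$ is large, that $\dot p\in P_\eta\cap N$, and that $\dot p\res\xi\in\dot G_\xi$.
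Then some $(N,P_\eta)$-generic $q'$ with $q'\res\xi=q$ forces that $\dot p\in\dot G_\eta$ and that
$\Y(\dot G_\eta\cap N)$ is large.
\end{lem}

\begin{proof}
We use induction on $\eta$, and may assume $\xi<\eta$. Enumerate $N\cap H_\theta$ as $(z_n)_{n<\omega}$.

\emph{Successor case.} By induction we may assume $\eta=\xi+1$. Work in $V[G]$, where $q\in G\subseteq P_\xi$,
and put $Q=\dot Q_\xi[G]$. For each $k$ we define an offer in $N[G]$. Take $B\in\Y(G\cap N)$ of type
$\omega^{k+1}+2$ with $z_0,\dots,z_k\in\min B$. Let $\tau$ be a witnessing conjugation and
$L^-\in L^+$ the last two members of $B$. By invariance, following $\tau$ with the last coordinate of
$\dot G_{\xi+1}$ gives a conjugation $\tau'\in\min B$ at $\xi+1$.

Let $u$ be given by \eqref{e:bound} for $\tau'$. Then $u\res\xi\in\tau[\G]\cap L^+\subseteq G$. So
$u(\xi)[G]$ has an extension $r\in N[G]$ below $w(\xi)[G]$ for all $w\in\tau'[\G]\cap L^-$. Let $L_j$ be the
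member of $B$ in position $\omega^k\cdot j$. The $k$th offer is $(r,(L_j[G])_{j<\omega})$.

Suppose that $v$ accepts this offer by means of $j$ and $\dot\pi[G]$, where $\dot\pi\in L_j$. Define a
conjugation $\tau''\in L_j$ as follows. Take the filter named by $\tau'$, interpret $\dot\pi$ by its first
$\xi$ coordinates, and move the last coordinate by the resulting map. If that map is not a cone isomorphism
whose domain meets the last coordinate, make no change. For generic $f\subseteq Q$ containing $v$ we then have
$(G*f)\cap L_{j+1}=\tau''[\G]\cap L_{j+1}$. Indeed, both sides begin with $G\cap L_{j+1}$, and on both sides the last
coordinate is the $\dot\pi[G]$-image of the filter that $r$ induces on $L_{j+1}[G]$. Thus $(G*f)\cap N$
follows $\G$ on the interval $[L_j,L_{j+1})$ of $B$, which has type $\omega^k$.

By (P3), $\dot p[G](\xi)$ has an $N[G]$-generic extension $v$ accepting infinitely many of the offers.
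Append a name for $v$ to $q$.

\emph{Limit case.} Let $\xi=\xi_0<\xi_1<\cdots$ be cofinal in $N\cap\eta$. Starting from $q$ and $\dot p$,
we construct $q_n\in P_{\xi_n}$ and $\dot p_n$ satisfying the hypotheses of the lemma at $\xi_n$.

To define $\dot p_{n+1}$, work in $V[G]$ with $q_n\in G$. Take $B\in\Y(G\cap N)$ of type $\omega^n+2$ with
$\eta,p_n,z_0,\dots,z_n\in\min B$, and let $\tau$, $L^-$, $L^+$ be as before. Then
$p_n\res\xi_n\in\tau[\G]$. By Lemma~\ref{l:conj} and elementarity there is a conjugation $\tau'\in\min B$
at $\eta$ such that $\tau'[\G]$ extends $\tau[\G]$ and contains $p_n$. Let $p_{n+1}$ be given by
\eqref{e:bound} for $\tau'$. Then $p_{n+1}\le p_n$ and $p_{n+1}\res\xi_n\in G$. Also $p_{n+1}$ is completely
generic for $L^-$, and it forces $\dot G_\eta\cap L=\tau'[\G]\cap L$ for all $L\in B\setminus\{L^+\}$.

The induction hypothesis, applied to $q_n$ and $\dot p_{n+1}\res\xi_{n+1}$, gives $q_{n+1}$. The $p_n$
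decrease and have supports included in $N$, so $q'=\bigcup_nq_n$ forces every $\dot p_n$ into
$\dot G_\eta$. It is therefore as required.
\end{proof}

\subsection{The iteration}

The next lemma, together with Lemma~\ref{l:succ}, proves Theorem~\ref{iteration}.

\begin{lem}
If $\beta$ is a limit ordinal and $(\mathrm C_\eta)$ holds for all $\eta<\beta$, then $(\mathrm C_\beta)$ holds.
\end{lem}

\begin{proof}
Let $M,\alpha,G^l,g,p$ be given. Take conjugations $\tau_l$ with $G^l=\tau_l[G^1]$.
As $V[G^1]$ has no new countable subsets of $V$, there are in $V$ countable elementary submodels
$N\in N_1\in N_2$ of $H_\chi$, with $M,\mu,\theta,\tau_1,\dots,\tau_k\in N$, such that every $G^l$ is generic over all
three. Then $g\in N$ and $G^l\cap N\in N_1$. Choose an $N$-generic filter $\G\in N_1$ on $P_\beta$
extending $G^1\cap N$, and use the notation of \S\ref{s:blocks}.

From now on work in $V$. Let $\alpha=\alpha_0<\alpha_1<\cdots$ be cofinal in $M\cap\beta$, and let $(D_m)$
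list the dense open subsets of $P_\beta$ in $M$. Call an $N$-generic filter on $P_{\alpha_n}$ a filter of
\emph{level} $n$. We construct $M$-generic filters $g_m\in N$ on $P_{\alpha_m}$, conditions
$p_m\in P_\beta\cap M$, and increasing finite sets $\K_m\subseteq N_1$ of filters of level at most $m$, so that:
\begin{enumerate}[label=(\roman*)]
\item $p_m\res\alpha_m\in g_m$, $g_{m+1}\res\alpha_m=g_m$, $p_{m+1}\le p_m$ and $p_{m+1}\in D_m$;
\item the family $\Y_m$ of blocks on which all members of $\K_m$ follow $\G$ is large;
\item for each $K\in\K_m$, of level $n$ say, $g_m$ has a lower bound $u_K\in P_{\alpha_m}\cap N$ with
$u_K\res\alpha_n\in K$.
\end{enumerate}
Begin with $g_0=g$, $p_0=p$ and $\K_0=\{G^l\cap N:1\le l\le k\}$. Fix a list of $N_2$ in which each element
occurs infinitely often. Step $m$ has two parts.

\emph{Adding a filter.} Put $\K_{m+1}=\K_m$, unless the $m$th entry of the list is an $N_1$-generic filter $H$
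on some $P_{\alpha_n}$, $n<m$, with $K=H\cap N\in\K_m$. In that case some $v\in H$ forces
$\dot G_{\alpha_n}\cap N=K$. Consider the conditions $w\in P_{\alpha_{n+1}}$ that are lower bounds of a filter $K'$ of
level $n+1$ such that $u_K\res\alpha_{n+1}\in K'$ and $\Y_m(K')$ is large. Their restrictions to $\alpha_n$ are
dense below $v$: apply Lemma~\ref{l:ext}, and then decide $\dot G_{\alpha_{n+1}}\cap N$. This set of
restrictions belongs to $N_1$. So there are such $w,K'\in N_1$ with $w\res\alpha_n\in H$. Put
$\K_{m+1}=\K_m\cup\{K'\}$ and $u_{K'}=u_K$. Clause (ii) persists.

\emph{Extending $g_m$.} Choose $p_{m+1}\le p_m$ in $D_m\cap M$ with $p_{m+1}\res\alpha_m\in g_m$. Choose
a block in $\Y_{m+1}$ whose first member $L$ contains $M$, $g_m$ and all $u_K$. Let $\tau_K\in L$, for
$K\in\K_{m+1}$, be the witnessing conjugations. Argue in $L[\G\cap L]$. By Lemma~\ref{l:conj}, the filter named
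by $\tau_K$ extends to a conjugate $G_K$ of $\G\res\alpha_m$ containing $u_K$. All the $G_K$ have trace $g_m$
on $M$. So $(\mathrm C_{\alpha_{m+1}})$ gives $g_{m+1}\in L$ containing $p_{m+1}\res\alpha_{m+1}$, with lower bounds
$u'_K\in L$ such that $u'_K\res\alpha_m\in G_K$. If $K$ has level $n$, then
$u'_K\res\alpha_n\in\tau_K[\G]\cap L\subseteq K$. Thus (i) and (iii) persist.

Let $\K=\bigcup_m\K_m$, and let $g'$ be the $M$-generic filter generated by the $p_m$. By (iii), each member
of $\K$ of level $n$ includes $g_n$. Fix $l$. We find $q_n\in P_{\alpha_n}$, generic for both $N_1$ and $N_2$,
with $q_0\in G^l$, $q_{n+1}\res\alpha_n=q_n$ and $q_n\Vdash\dot G_{\alpha_n}\cap N\in\K$.

The choice of the models provides $q_0$. If $G\ni q_n$ is generic, then $H=G\cap N_1$ is $N_1$-generic and
lies in $N_2[G]\cap V=N_2$. So $H$ was treated in the construction, and some $w\in N_1$ with $w\res\alpha_n\in G$
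is a lower bound of a member of $\K$ of level $n+1$. By Fact~\ref{f:ext}, $w$ has an $N_1$-generic extension
$w'$ with $w'\res\alpha_n\in G$, and by elementarity we may take $w'\in N_2$. Fact~\ref{f:ext}, applied to $N_2$ and a
name for $w'$, gives $q_{n+1}$.

The condition $q^l=\bigcup_nq_n$ is below every $g_n$. The support of each $p_m$ is included in $M$, so
$q^l$ is a lower bound of $g'$.
\end{proof}

\section{The Forcing Notions}

\subsection{Forcing notion for all $P$-ideals}

A $P$-ideal on $\oone$ is \emph{thick on} a stationary set $S$ if no stationary subset of $S$ is orthogonal to it.
Call $I$ \emph{solid} if $I\cap I'$ is thick on $S$ whenever the $P$-ideal $I'$ is thick on $S$. Finite
intersections of solid ideals are solid, and hence thick on $\oone$.

Let $\Omega$ be the set of pairs $i=(I,\nu)$, where $I$ is a $P$-ideal on $\oone$ and $\nu<\oone$, and write
$I_i=I$. For $x\subseteq\Omega\times\oone$ let $x(i)$ be its section at $i$, and let $x\res a=x\cap(a\times\oone)$. For
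finite $a\subseteq\Omega$ let $J_a$ be the $P$-ideal of all $x\subseteq a\times\oone$ with $x(i)\in I_i$ for $i\in a$.

A \emph{neighbourhood on $a$} is a set $U\subseteq J_a$, closed under subsets, such that each $y\in J_a$ has
a cofinite subset in $U$. We regard $a$ as part of $U$. For $b\subseteq\Omega\times\oone$ put
\[
U/b=\{z\in J_a: z\cup(b\res a)\in U\}.
\]
If $U/b$ is a neighbourhood, then $b\res a\in U$, and $U/b'$ is a neighbourhood for all $b'\subseteq b$.

\begin{lem}\label{l:nbhd}
Let $U$ be a neighbourhood on $a$. Each $y\in J_a$ has a cofinite subset $y'$ such that $U/y'$ is a
neighbourhood. For $e\subseteq a$, the set of $\xi$ such that $U/(e\times\{\xi\})$ is not a neighbourhood is
orthogonal to $\bigcap_{i\in e}I_i$.
\end{lem}

\begin{proof}
If the first assertion fails, then for each finite $s\subseteq y$ there is $y_s\in J_a$ with
$(y\setminus s)\cup(y_s\setminus t)\notin U$ for all finite $t$. Some $z\in U$ almost includes $y$ and all the $y_s$.
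Taking $s=y\setminus z$ and $t=y_s\setminus z$ gives a contradiction. For the second assertion apply the first to
$e\times x$, where $x\in\bigcap_{i\in e}I_i$.
\end{proof}

\begin{defn}
$\Qb$ consists of all $p=(d_p,\gamma_p,x_p,\U_p)$ such that
\begin{enumerate}[label=(\roman*)]
\item $d_p\subseteq\Omega$ is countable, $\gamma_p<\oone$ and $x_p\subseteq d_p\times\gamma_p$;
\item $x_p(i)\in I_i$ for all $i$, and $x_p(i)$ is closed in $\oone$ if $I_i$ is solid;
\item $\U_p$ is a countable set of neighbourhoods on finite subsets of $d_p$.
\end{enumerate}
Put $b(p,q)=(x_q\res d_p)\setminus x_p$. We let $q\le p$ if $d_q\supseteq d_p$, $\gamma_q\ge\gamma_p$,
$x_q\cap(d_p\times\gamma_p)=x_p$, and $U/b(p,q)\in\U_q$ for all $U\in\U_p$.
For a filter $G$ put $X_i=\bigcup_{p\in G}x_p(i)$.
\end{defn}

The poset $\Qb$ is definable without parameters. Any of $d_p$, $\gamma_p$ and $\U_p$ can be enlarged while $x_p$ is
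kept fixed.

\begin{lem}\label{l:dense}
Let $D\subseteq\Qb$ be dense, $p\in\Qb$, and $a\subseteq d_p$ finite. There is $y\in J_a$ such that for every finite
$s$, some $q\le p$ in $D$ has $b(p,q)\res a\subseteq y\setminus s$.
\end{lem}

\begin{proof}
Otherwise the set $U$ of those $z\in J_a$ that include no $b(p,q)\res a$ with $q\le p$ in $D$ is a neighbourhood.
Add $U$ to $\U_p$ and extend to some $q\in D$. Then $b(p,q)\res a\in U$, which is absurd.
\end{proof}

Let $M$ be a model for $\Qb$ and $p\in\Qb\cap M$. A \emph{constraint} on $p$ is a pair $(a,y)$, where
$a\subseteq d_p$ is finite and $y\subseteq a\times\delta_M$ almost includes every member of $J_a\cap M$. An extension $q$
\emph{respects} it if $b(p,q)\res a\subseteq y$. Finitely many constraints combine into one, by intersecting the
sections prescribed at each index. So by Lemma~\ref{l:dense} and elementarity, we can enter any dense set of
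$M$, inside $M$, while respecting finitely many constraints.

\begin{lem}\label{l:fusion}
Let $M$ be a model for $\Qb$ and $\delta=\delta_M$. Let $e\subseteq\Omega\cap M$ contain all $i\in\Omega\cap M$ with $I_i$ solid.
Suppose that for finite $e'\subseteq e$, no set in $M$ orthogonal to $\bigcap_{i\in e'}I_i$ contains $\delta$.
Then there is a strategy assigning to each descending sequence $p_0,\dots,p_n$ in $\Qb\cap M$ a constraint on
$p_n$, with the following property. If $(p_n)_{n<\omega}$ generates an $M$-generic filter and each $p_{n+1}$ respects
the assigned constraint, then the sequence has a lower bound $q$ with
\[
d_q=\Omega\cap M,\qquad\gamma_q=\delta+1,\qquad x_q=\bigcup_nx_{p_n}\cup(e\times\{\delta\}).
\]
\end{lem}

\begin{proof}
Choose $y\subseteq(\Omega\cap M)\times\delta$ such that each $y(i)$ is in $I_i$ and almost includes all members of $I_i\cap M$.
The strategy attends to one task at each step, and maintains all constraints imposed earlier.

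For each $i\in\Omega\cap M$ it requires, from some step on, that new points of section $i$ lie in $y(i)$.
For each $m$ and each $U\in\U_{p_m}$, on $a$ say, it acts at some step $n\ge m$. Then $U'=U/b(p_m,p_n)$ is a
neighbourhood in $M$. By Lemma~\ref{l:nbhd} and the hypothesis, so is $U'/(e\times\{\delta\})$, though it need not lie in $M$. By
Lemma~\ref{l:nbhd} again there is a cofinite $y'\subseteq y\res a$ such that $U'/((e\times\{\delta\})\cup y')$ is a
neighbourhood. The strategy imposes $(a,y')$ from then on.

The first requirements give $x_q(i)\in I_i$, and the sections at solid indices are closed. The second make every
$U/b(p_m,q)$ with $U\in\U_{p_m}$ a neighbourhood. Let $\U_q$ be the set of these.
\end{proof}

The hypothesis always holds when $e$ is exactly the set of solid indices in $M$, since the orthogonal sets in
question are then nonstationary.

\begin{lem}\label{l:pliable}
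$\Qb$ is pliable and has the pic.
\end{lem}

\begin{proof}
Permutations of $\Omega$ preserving $i\mapsto I_i$ induce automorphisms, and conditions with disjoint domains are
compatible. This gives (P1).

For (P2), note that each $h_l$ fixes $\delta_M$ pointwise, so constraints for $M_l$ pull back to constraints for $M$.
Build an $M$-generic sequence $(p_n)$ below $p$ that respects at each step the pullbacks of the $k$ constraints
assigned by Lemma~\ref{l:fusion} to the sequences $h_l(p_0),\dots,h_l(p_n)$. Each image sequence then has a lower bound.
For the pic, do this with the identity and $h$. The two lower bounds have the same height and the same sections on
$\Omega\cap M_1\cap M_2$, so their coordinatewise union extends both.

For (P3), build a sequence in $N$ according to the strategy of Lemma~\ref{l:fusion}, alternately entering dense sets and
accepting offers. It suffices to show that if $(r,\vec L)$ is an offer with $p\in L_0$, and $(a,y)$ is a constraint on $p$,
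then some $q\le p$ in $N$ respects the constraint and accepts the offer.

Write $\delta_j=\delta_{L_j}$. As $x_r\res a\in J_a\cap N$, the set $(x_r\res a)\setminus y$ is finite. Choose $j\ge1$ such that it misses
$a\times[\delta_{j-1},\delta_{j+2})$. By genericity, $r$ extends some $r_0\in L_j$ with $d_{r_0}\supseteq d_p$,
$\gamma_{r_0}\ge\delta_{j-1}$ and $\U_{r_0}\supseteq\U_p$. The map
\[
\pi(u)=\bigl(d_u,\gamma_u,(x_u\setminus x_{r_0})\cup x_p,\U_u\bigr)
\]
lies in $L_j$. It is an isomorphism from the cone of $r_0$ onto the cone of $\pi(r_0)$, and $\pi(r_0)\le p$.
By (P2), the conditions that extend or are incompatible with each member of $\Qb\cap L_{j+1}$ are dense. So $r$
extends such a condition $r_1\in L_{j+2}$. Then $q=\pi(r_1)$ accepts the offer, and
$b(p,q)\res a=x_r\cap(a\times[\gamma_{r_0},\gamma_{r_1}))\subseteq y$.
\end{proof}

\begin{lem}\label{l:effect}
Let $i\in\Omega$ and $I=I_i$. Then $\Qb$ forces that $X_i$ is locally in $I$. Moreover:
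\begin{enumerate}[label=\textup{(\alph*)}]
\item if $I$ is thick on $S$, it forces that $X_i\cap S$ is stationary;
\item if $I$ is solid, it forces that $X_i$ is a club;
\item if $I$ is not solid, then for some $i'$ and $S$ it forces that $X_{i'}\cap S$ is stationary and orthogonal to $I$;
\item if $\oone$ is not a countable union of sets orthogonal to $I$, it forces that $X_i$ is uncountable.
\end{enumerate}
\end{lem}

\begin{proof}
Each bounded part of $X_i$ is included in some $x_p(i)$. For (a), given $p$ and a name for a club, take a model $M$
containing these, $i$ and $S$, with $\delta_M\in S$. Let $e$ consist of $i$ and the solid indices in $M$. Finite intersections
of the corresponding ideals are thick on $S$, so Lemma~\ref{l:fusion} applies. The resulting condition forces $\delta_M$ into $X_i$
and into the club. Clause (b) follows. For (c), there are a $P$-ideal $I_{i'}$ and a stationary $S$ such that $I_{i'}$ is thick on $S$
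and $S$ is orthogonal to $I\cap I_{i'}$; apply (a) to $i'$. For (d), let $i\in d_p$. By Lemma~\ref{l:nbhd} there are arbitrarily
large $\xi$ such that $U/\{(i,\xi)\}$ is a neighbourhood for all $U\in\U_p$. Any such $\xi\ge\gamma_p$ can be added to section $i$.
\end{proof}

\subsection{Forcing notion for a guessed branch}\label{s:tree}

Assume $\ch$. Fix an enumeration $\vec z=(z_\nu)_{\nu<\oone}$ of $H_{\aleph_1}$, and let $\ind(x)$ be the least $\nu$ with
$z_\nu=x$. Fix also $\Sc\subseteq\omega_1^{<\oone}$ closed under initial segments.

A \emph{prenode} is a triple $t=(c_t,k_t,\sigma_t)$, where $c_t\subseteq\oone$ is nonempty, closed and bounded,
$k_t:c_t\to\omega$ is a colouring, and $\sigma_t\in\Sc$ has domain $\hit(t)=\max c_t$. Prenodes form a tree, in which the
initial segments of $t$ are
\[
t|\xi=\bigl(c_t\cap(\xi+1),\,k_t\res(\xi+1),\,\sigma_t\res\xi\bigr)\qquad(\xi\in c_t).
\]
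Put $t^m=\{t|\xi:k_t(\xi)\le m\}$. For a set $y$ of prenodes, $y(\eta,\lambda)$ is the set of its members with height in the open interval
$(\eta,\lambda)$. Two sets \emph{clash} if some member of one and some member of the other are distinct and have the
same height. A set is \emph{clash-free} if it does not clash with itself.

We define sets $A_\lambda$, for countable limit $\lambda$, by simultaneous recursion with the following notions.

\begin{defn}
Let $y$ be a countable set of prenodes.
\begin{enumerate}[label=(\roman*)]
\item $y$ is \emph{guessed} if it has finitely many members of each height and, for each limit $\lambda$, there is
$\eta<\lambda$ with $y(\eta,\lambda)\subseteq A_\lambda$.
\item A prenode $t$ is a \emph{node} if every $t^m$ is guessed. The tree of nodes is $T=T(\vec z,\Sc)$.
\item $Z(y)$ is the set of limit $\lambda$ such that no $y(\eta,\lambda)$ with $\eta<\lambda$ is a finite union of chains.
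A set $Z\subseteq\oone$ is \emph{thin} if $\otp(Z\cap\gamma)<\gamma$ for each infinite additively indecomposable $\gamma<\oone$.
\item $\J$ is the family of guessed $y\subseteq T$ with $Z(y)$ thin. Its members with heights bounded below $\lambda$ form $\J_{<\lambda}$.
\end{enumerate}
\end{defn}

The family $\J$ is an ideal containing all guessed chains of nodes, and $\J_{<\lambda}$ depends only on the
$A_{\lambda'}$ with $\lambda'<\lambda$. To define $A_\lambda$, let $e:\omega\to\lambda$ be the bijection of least index. Start with the empty
set, and at step $n$ perform the following two operations with $z=z_{e(n)}$.
\begin{itemize}
\item If $z\in\J_{<\lambda}$, add each member of $z$ that shares its height with no other member of $z$ or of the current set.
\item If $z\subseteq\J_{<\lambda}$, and some $u\in z$ has clash-free union with the current set, add the members of the
$u$ of least index with this property.
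\end{itemize}
After each step we have a clash-free member of $\J_{<\lambda}$. Let $A_\lambda$ be the union of these sets.

As every $A_\lambda$ is clash-free, a guessed set has two members of the same height at only finitely many heights.
Otherwise these heights would accumulate at some $\lambda$. The following are now immediate.
\begin{enumerate}[label=(G\arabic*)]
\item Two members of $\J$ clash at only finitely many heights.
\item If $y\in\J_{<\lambda}$ and $\ind(y)<\lambda$, then $y\subseteq^*A_\lambda$.
\item Let $X\subseteq\J_{<\lambda}$ be a countable family of chains with $\ind(X)<\lambda$. If no member of $\J$ clashes with
all members of $X$, then $A_\lambda$ includes a member of $X$.
\item $A_\lambda$ is determined by $\vec z$ and $\Sc\cap\omega_1^{<\lambda}$.
\end{enumerate}

\begin{defn}
The sentence $\psi$ says: for every enumeration $\vec z$ of $H_{\aleph_1}$ in type $\oone$ and every $\Sc$ as above with a cofinal
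branch, $T(\vec z,\Sc)$ has an uncountable chain.
\end{defn}

The condition $H=H_{\aleph_1}$ is $\Pi_1$, and the recursion is $\Delta_1$ in $H$, $\vec z$ and $\Sc$. So $\psi$ is $\Pi_2$ over
$(H_{\aleph_2},\in)$. It holds vacuously when $\ch$ fails.

\emph{For the rest of this subsection, $\sigma^*$ is a cofinal branch of $\Sc$, and $T$ has no uncountable chain.}

\begin{lem}\label{l:cover}
There is no uncountable $X\subseteq\oone$ such that each $X\cap\gamma$ is included in the set of heights of some member of $\J$.
\end{lem}

\begin{proof}
Otherwise choose $f_\gamma\in\J$ with exactly one node of each height in $X\cap\gamma$, and no others. By (G1), $f_\gamma$ and
$f_{\gamma'}$ differ by a finite set below $\gamma$, for $\gamma<\gamma'$. So the sets $Z(f_\gamma)$ are the initial segments of one set $Z$.
It is closed and thin, hence bounded. Thus for each large limit $\lambda$ some $f_\lambda(\eta,\lambda)$ is a finite union of
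chains. Press down on $\eta$ and remove an initial segment of $X$. We may then assume that every $f_\gamma$ is a finite union of chains.

For each limit point $\lambda$ of $X$ choose a chain $e_\lambda\subseteq f_\lambda$ with heights cofinal in $\lambda$, and let $\bar e_\lambda$ be
its downward closure. Given infinitely many $\lambda$ below some $\gamma$, each $e_\lambda$ is almost included in $f_\gamma$. So two of
them meet the same chain of $f_\gamma$ cofinally, and the corresponding $\bar e_\lambda$ are comparable under inclusion. By the
Dushnik--Miller relation $\oone\to(\oone,\omega)^2$, uncountably many $\bar e_\lambda$ are pairwise comparable. Their union is an
uncountable chain.
\end{proof}

\begin{defn}
A \emph{promise} is a pair $P=(m,(W_\gamma)_{\gamma<\oone})$ with $m<\omega$ and all $W_\gamma\in\J$. A prenode $t$ \emph{keeps} it if
\[
\Gamma(t,P)=\{\gamma:W_\gamma\text{ does not clash with }t^m\}
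\]
is uncountable. The poset $R=R(\vec z,\Sc,\sigma^*)$ consists of all $p=(t_p,\U_p)$, where $t_p\in T$,
$\sigma_{t_p}\subseteq\sigma^*$, and $\U_p$ is a countable set of promises kept by $t_p$. We let $q\le p$ if $t_q$ extends $t_p$ and
$\U_q\supseteq\U_p$. In that case put $\Delta_m(p,q)=t_q^m\setminus t_p^m$. The height of $p$ is that of $t_p$.
\end{defn}

\begin{lem}\label{l:point}
Let $p\in R$ and $P=(m,\vec W)\in\U_p$. For all but countably many $\xi$, there are uncountably many $\gamma\in\Gamma(t_p,P)$ such
that $W_\gamma$ has no node of height $\xi$. Hence every sufficiently large $\xi$ can be added to $c_{t_p}$, with any colour, and $R$
adds a chain of $T$ with cofinal heights.
\end{lem}

\begin{proof}
Any countably many exceptional $\xi$ are heights of nodes of a single $W_\gamma$. Apply Lemma~\ref{l:cover}.
\end{proof}

\begin{lem}\label{l:enter}
Let $D\subseteq R$ be dense, $p\in R$, $m<\omega$ and $\eta<\oone$. There is $y\in\J$, with all heights above $\eta$, such that for every
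finite $s$ some $q\le p$ in $D$ has $\Delta_m(p,q)\subseteq y\setminus s$.
\end{lem}

\begin{proof}
For $\gamma<\oone$, extend $p$ to $p_\gamma$ by adding one point above $\gamma$, of colour $m+1$. We claim that there is a countable
\[
X_\gamma\subseteq\{\Delta_m(p,q):q\le p_\gamma,\ q\in D\}
\]
such that no member of $\J$ clashes with all members of $X_\gamma$. If not, list the right-hand side as $(u_\nu)_{\nu<\oone}$, and choose
$W_\beta\in\J$ clashing with all $u_\nu$, $\nu<\beta$. We may assume that $W_\beta$ lies above the height of $p_\gamma$. Add the promise
$(m,\vec W)$ to $p_\gamma$ and extend to $q\in D$. Then $\Delta_m(p,q)$ is some $u_\nu$, so $t_q$ does not keep the promise. This proves the claim.

Choose a limit $\lambda>\eta$ such that $X_\gamma\subseteq\J_{<\lambda}$ and $\ind(X_\gamma)<\lambda$ for all $\gamma<\lambda$. Let
$\eta=\gamma_0<\gamma_1<\cdots$ converge to $\lambda$. By (G3) choose $v_n\in X_{\gamma_n}$ with $v_n\subseteq A_\lambda$, and put $y=\bigcup_nv_n$.
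Below any $\lambda'<\lambda$ the set $y$ is a finite union of guessed chains. So $y$ is guessed and $Z(y)\subseteq\{\lambda\}$. A finite set
meets only finitely many $v_n$.
\end{proof}

\begin{lem}\label{l:keep}
Let $M$ be a model for $R$, $\delta=\delta_M$, $q\in R\cap M$ and $P=(m,\vec W)\in\U_q$. Call a set $a$ \emph{safe} if $P$ is kept by every
prenode $t$ of height $\delta$ extending $t_q$ with $t^m\setminus t_q^m\subseteq a\cup\{t\}$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $A_\delta(\eta,\delta)$ is safe for some $\eta=F_M(q,P)<\delta$.
\item Every $y\in\J$ has a safe cofinite subset.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{l:point} and elementarity, there are uncountably many $\gamma\in\Gamma(t_q,P)$ such that $W_\gamma$ has no node of height
$\delta$. Uncountably many of these satisfy $W_\gamma(\eta,\delta)\subseteq A_\delta$ with the same $\eta$, which gives (a). By (G1), for uncountably
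many of them the members of $y$ that clash with $W_\gamma$ form the same finite set, which gives (b).
\end{proof}

Let $M$ be a model for $R$ and $\delta=\delta_M$. A \emph{demand} is a pair $(a,F)$, where $a\subseteq T\cap M$ almost includes each member of
$\J\cap M$, and $F:M\times M\to\delta$. An $M$-generic filter $g$ \emph{obeys} it if for all $q_0\in g$, $P\in\U_{q_0}$ and $m<\omega$ there is
$q\le q_0$ in $g$ such that
\[
\Delta_m(q,r)\subseteq a\bigl(F(q,P),\delta\bigr)\quad\text{for all }r\le q\text{ in }g.
\]
By (G2), $(A_\delta\cap M,F_M)$ is a demand, where $F_M$ is extended by $0$.

\begin{lem}\label{l:complete}
\begin{enumerate}[label=\textup{(\alph*)}]
\item Given demands $(a_l,F_l)$ for $l<\omega$, $p\in R\cap M$, $m<\omega$ and $\eta<\delta$, there is an $M$-generic $g\ni p$ obeying all the
demands, with $\Delta_m(p,r)\subseteq a_0(\eta,\delta)$ for all $r\le p$ in $g$.
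\item If $g$ obeys $(A_\delta\cap M,F_M)$, then $g$ has a lower bound of height $\delta$, with any prescribed colour at $\delta$.
\item $R$ is $\mathbb D$-complete and has the pic.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Enumerate $M$ in type $\omega$ and put $p_0=p$. Given $p_n$, choose $\eta_n<\delta$ above $\eta$, above the earlier $\eta_{n'}$, and above
$F_l(p_n,P)$ for $l\le n$ and $P$ among the first $n$ elements of $M$. By Lemma~\ref{l:enter}, applied in $M$, there is $p_{n+1}\le p_n$ in
$M$ and in its $n$th dense set such that $\Delta_{m+n}(p_n,p_{n+1})\subseteq(a_0\cap\dots\cap a_n)(\eta_n,\delta)$. These conditions generate $g$.

(b) Let $t$ be the union of the $t_q$, $q\in g$, with the point $\delta$ added. By genericity some member of $g$ carries a promise. So by
obedience every $t^m$ has a tail below $\delta$ inside $A_\delta$, and $t$ is a node. By Lemma~\ref{l:keep}(a) it keeps all promises
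occurring in $g$.

(c) Demands can be coded by subsets of $M$, and being a demand and obeying one are first order over $M$ with the relevant
predicates. Let $\mathcal G_X$ consist of the $M$-generic $g\ni p$ that obey the demand coded by $X$, if there is one. Then (a) and (b) give
$\mathbb D$-completeness. If $h:M_1\to M_2$ is as in the pic, then $h$ fixes $H_{\aleph_1}\cap M_1$ pointwise, so $t_{h(q)}=t_q$. Take $g$ obeying
the demand in (b) for $M_1$ and the pullback of the one for $M_2$. Then $g$ and $h[g]$ have lower bounds with the same node, and we
take the union of their promises.
\end{proof}

\begin{lem}\label{l:alpha}
$R$ is ${<}\oone$-proper.
\end{lem}

\begin{proof}
Let $(M_j)_{j\le\alpha}$ be a chain as in the definition, $\delta_j=\delta_{M_j}$ and $\delta_{-1}=0$. Since $j<\delta_j$, the set
$\{\delta_j:j\le\alpha\}$ is thin. By induction on $j$ we find $y_j\in\J$, with heights below $\delta_j$ and
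$Z(y_j)\subseteq\{\delta_l:l\le j\}$, such that:
\begin{itemize}[label=$(\dagger_j)$]
\item Let $-1\le i<j$, let $p\in R\cap M_{i+1}$ have height at least $\delta_i$, let $m<\omega$, and let $s$ be finite. Then there is $q\le p$ of
height $\delta_j$, completely generic for all $M_l$ with $i<l\le j$, such that $\Delta_m(p,q)\subseteq y_j\setminus s$.
\end{itemize}
The lemma is the case $i=-1$, $j=\alpha$. For $j<\alpha$, elementarity lets us take $y_j$, and then each $q$, in $M_{j+1}$.

Suppose $j$ is not a limit, and put $y_{-1}=\emptyset$. List $(R\cap M_j)\times\omega$ as $(p_n,m_n)$ with infinite repetitions, and let $(\eta_n)$
increase to $\delta_j$. By Lemma~\ref{l:complete}, giving $\delta_j$ the colour $m_n+1$, there is $q_n\le p_n$ of height $\delta_j$, completely generic
for $M_j$, with $\Delta_{m_n}(p_n,q_n)\subseteq A_{\delta_j}(\eta_n,\delta_j)$. Put
\[
y_j=y_{j-1}\cup\bigcup_n\Delta_{m_n}(p_n,q_n).
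\]
As in Lemma~\ref{l:enter}, $y_j$ is guessed and $Z(y_j)\subseteq Z(y_{j-1})\cup\{\delta_j\}$. To verify $(\dagger_j)$, first use $(\dagger_{j-1})$ if $i<j-1$.
Then pass to $q_n$ for a suitable large $n$.

Suppose $j$ is a limit. Let $-1=j_0<j_1<\cdots$ converge to $j$, and put
\[
y_j=A_{\delta_j}\cap\bigcup_ny_{j_{n+1}}(\delta_{j_n},\delta_{j_{n+1}}).
\]
This set is guessed, and $Z(y_j)\subseteq\{\delta_l:l\le j\}$. By (G2), the intersection removes only finitely many nodes from each term of the
union. Let $i,p,m,s$ be given, with $j_{n_0}\le i<j_{n_0+1}$, and put $p_{n_0}=p$. For $n\ge n_0$ use $(\dagger_{j_{n+1}})$ to choose
$p_{n+1}\le p_n$ in $M_{j_{n+1}+1}$, of height $\delta_{j_{n+1}}$ and completely generic for the intervening models, with
\[
\Delta_{m+n}(p_n,p_{n+1})\subseteq y_j\setminus s_n.
\]
Here the $s_n$ are increasing finite sets including $s$. By Lemma~\ref{l:keep}(b) and bookkeeping, we choose them so that for each promise
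$P=(m',\vec W)$ that appears, $y_j\setminus s_n$ is safe for $M_j$, $p_n$ and $P$ at some $n\ge m'$.

Let $t$ be the union of the $t_{p_n}$, with $\delta_j$ added in colour $m+1$. It is a node because $y_j\subseteq A_{\delta_j}$, and it keeps all the promises.
The resulting lower bound is completely generic for $M_j$ by continuity of the chain, and it witnesses $(\dagger_j)$.
\end{proof}

\section{Guessed Branches against CH}\label{s:contra}

In this section we assume $\ch$, $\phi$ and $\psi$, and derive a contradiction. Fix $\vec z$ as in \S\ref{s:tree}. By $\ch$, $\phi$ applies to every
$P$-ideal on $\oone$. An \emph{elementary chain} will mean a continuous chain $(M_\alpha)_{\alpha<\oone}$ of countable elementary submodels of
$H_{\aleph_2}$ with $\vec z\in M_0$ and $(M_\beta)_{\beta\le\alpha}\in M_{\alpha+1}$. We write $\delta_\alpha=\delta_{M_\alpha}$.

\begin{lem}\label{l:guess}
Suppose that $\Sc$ has a cofinal branch. Then there are a cofinal branch $\sigma$ of $\Sc$ and a club $E$ such that, for each $\lambda\in\acc(E)$ and all
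sufficiently large $\xi\in E\cap\lambda$, the set $A_\lambda$ has a node $v$ of height $\xi$ with $\sigma_v=\sigma\res\xi$.
\end{lem}

\begin{proof}
By $\psi$, $T(\vec z,\Sc)$ has a downward closed uncountable chain $b$. Its heights form a club $c$. Let $b_\xi$ be its node of height $\xi$, and
$\sigma=\bigcup_\xi\sigma_{b_\xi}$. For countable $x\subseteq c$, say that $x$ is guessed if $\{b_\xi:\xi\in x\}$ is. We need a club all of whose countable
subsets are guessed.

Take an elementary chain with $\Sc,b\in M_0$, and let $C=\{\delta_\alpha:\alpha<\oone\}\subseteq c$. Let $B_m$ be the set of $\xi\in C$ to which $b$ gives a
colour at most $m$. Each bounded part of $B_m$ is guessed. We construct guessed sets $a_\alpha\subseteq C\cap\delta_\alpha$ such that
\[
a_\alpha\cap\delta_\beta=^*a_\beta\quad(\beta<\alpha),\qquad B_m\cap\delta_\alpha\subseteq^*a_\alpha\quad(m<\omega).
\]
We always take the suitable set of least index, so that $a_\alpha\in M_{\alpha+1}$. The empty set is suitable at $0$, and $a_\alpha$ is suitable at
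$\alpha+1$. At a limit $\alpha$, let $0=\beta_0<\beta_1<\cdots$ converge to $\alpha$, and put
\[
a'=\bigcup_n\bigl((a_{\beta_{n+1}}\cup B_n)\cap[\delta_{\beta_n},\delta_{\beta_{n+1}})\bigr),\qquad
a=\{\xi\in a':b_\xi\in A_{\delta_\alpha}\}.
\]
By induction $a'\cap\delta_\beta=^*a_\beta$ for $\beta<\alpha$, and by (G2) the same holds for $a$. Hence $a$ is guessed. A tail of
$B_m\cap\delta_\alpha$ lies in $a$, because $B_m\cap\delta_\alpha$ is guessed. The rest is almost included in some $a_\beta$. So $a$ is suitable.

The sets $a_\alpha\cup(\delta_\alpha\setminus C)$ and the finite sets generate a $P$-ideal. Each $B_m$ is locally in it, and so is
$\oone\setminus C$. Therefore it has no uncountable orthogonal set. By $\phi$ some club is locally in it. Let $E$ be the intersection of
that club with $C$.
\end{proof}

\begin{lem}\label{l:index}
For every $f:\oone\to\oone$ there is a club $E$ such that, for each limit $\lambda$, every subset of $E\cap\lambda$ that is cofinal in $\lambda$ has
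index at least $f(\lambda)$.
\end{lem}

\begin{proof}
Choose $\ell_\lambda$ cofinal in $\lambda$, of type $\omega$, having infinite intersection with each cofinal subset of $\lambda$ of index below
$f(\lambda)$. The countable sets almost disjoint from all the $\ell_\lambda$ form a $P$-ideal, since only the countably many $\lambda\le\gamma$ matter for subsets of $\gamma$.
Every set of type $\omega^2$ has an infinite subset in this ideal. So $\phi$ gives a club $E$ that has finite intersection with each $\ell_\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}(c)]
Fix an elementary chain, and let $C_0=\{\delta_\alpha:\alpha<\oone\}$. For $\sigma\in\omega_1^{\le\oone}$ let $C(\sigma)$ be the set of nonzero limit
$\xi<\dom\sigma$ that are closed under $\sigma$. For $0<\zeta<\omega^2$ we define a tree $\Sc_\zeta$, with associated sets $A^\zeta_\lambda$, and clubs
$C_\zeta$ and $E_\zeta$.

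Call $d\subseteq\oone$ \emph{admissible at $\zeta$} if for all $\eta<\zeta$:
\begin{enumerate}[label=(\roman*)]
\item $d\subseteq\acc(C_\eta)$;
\item if $\eta>0$ and $\lambda\in d$ is a limit point of $d$, then for all sufficiently large $\xi\in d\cap\lambda$ the set $A^\eta_\lambda$ has a node $v$
of height $\xi$ with $C(\sigma_v)=C_\eta\cap\xi$;
\item if $\lambda<\lambda'$ are in $d$, then $\ind(C_\eta\cap\lambda)<\lambda'$; if moreover $\lambda$ is a limit point of $d$, then
$\min(C_\eta\setminus(\lambda+1))\le\ind(d\cap\lambda)$.
\end{enumerate}
Let $\Sc_\zeta$ be the set of $\sigma\in\omega_1^{<\oone}$ with $C(\sigma)$ admissible at $\zeta$. By (i), the minimum in (iii) is at most $\lambda'$. So by (G4)
and induction on $\zeta$,
\begin{equation}\label{e:local}
\Sc_\zeta\cap\omega_1^{<\lambda}\text{ and }A^\zeta_\lambda\text{ are computed uniformly from $\vec z$, $\lambda$ and }(C_\eta\cap\lambda)_{\eta<\zeta}.
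\end{equation}

Every sufficiently small club is admissible. Clause (ii) holds inside $\bigcap_{0<\eta<\zeta}E_\eta$, the first half of (iii) is a closure condition,
and the second half follows from Lemma~\ref{l:index}. Every club includes one of the form $C(\sigma)$, so $\Sc_\zeta$ has a cofinal branch. Let
$\sigma$ and $E_\zeta$ be given by Lemma~\ref{l:guess} for $\Sc_\zeta$, and put $C_\zeta=C(\sigma)$. This club is admissible at $\zeta$.

Let $C=\bigcap_{\zeta<\omega^2}C_\zeta$, and write $\vec d_\delta=(C_\zeta\cap\delta)_{\zeta<\omega^2}$ for $\delta\in C$. We claim that if $\delta<\delta'$ are consecutive
in $C$, then $\delta'$ is computed uniformly from $\vec z$ and $\vec d_\delta$, and $\vec d_{\delta'}$ from these and $C_0\cap\delta'$.

Put $n_\zeta=\min(C_\zeta\setminus(\delta+1))$ and $i_\zeta=\ind(C_\zeta\cap\delta)$. By (i) the $n_\zeta$ increase strictly, and by (iii)
\begin{equation}\label{e:interleave}
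n_\zeta\le i_{\zeta+1}<n_{\zeta+2}.
\end{equation}
So for $0<k<\omega$ the ordinal
\[
\xi_k=\sup_{\zeta<\omega\cdot k}n_\zeta=\sup_{\zeta<\omega\cdot k}i_{\zeta+1}
\]
is computed from $\vec d_\delta$. It lies in $C_\zeta$ for all $\zeta<\omega\cdot k$, and the $\xi_k$ increase strictly to $\delta'$. Now recover $C_\eta\cap\delta'$ by
recursion on $\eta>0$. By \eqref{e:local} we already know $A^\eta_{\delta'}$. By (ii) for $C_{\eta+1}$, for all large $k$ its unique node $v$ of height $\xi_k$
satisfies $C(\sigma_v)=C_\eta\cap\xi_k$. Thus $C_\eta\cap\delta'$ is the pointwise limit of these sets. This proves the claim.

At limit points of $C$ we take unions. It follows that for each $\delta\in C$, the sequence $\vec d_\delta$ is definable in $H_{\aleph_2}$ from $\vec z$,
$\vec d_{\min C}$ and $C_0\cap\delta$. Choose $\delta=\delta_\alpha\in C$ with $\vec d_{\min C}\in M_\alpha$. All three parameters lie in $M_{\alpha+1}$, and hence so
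does $C_1\cap\delta$. For this $\delta$ we get $i_1<\delta_{\alpha+1}=n_0$, contrary to \eqref{e:interleave}.
\end{proof}

\section{Models of CH}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $P_{\omega_2}$ be the iteration that forces at each stage with the poset $\Qb$ of the current model. It is invariant. By
Lemma~\ref{l:pliable}, Theorem~\ref{iteration}, Lemma~\ref{l:conj} and Fact~\ref{f:pic}, it is proper, adds no reals, is weakly homogeneous and
has the $\aleph_2$-cc.

Let $\nu=2^{\aleph_1}$ in $V$. Under $\ch$ we have $|\Qb|\le2^{\aleph_1}$. Since $\nu^{\aleph_1}=\nu$, the usual induction on nice names shows that every
$P_\xi$ has a dense subset of size at most $\nu$ and forces $2^{\aleph_1}=\nu$. For uncountable $\kappa$ there are then at most $\nu^\kappa=2^\kappa$ nice
names for subsets of $\kappa$. So cardinal arithmetic is unchanged.

Let $I$ be a $P$-ideal on $\oone$ in the final model. It has size $\aleph_1$, so it lies in some $V[G_\xi]$ with $\xi<\omega_2$, and it is a $P$-ideal there.
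By Lemma~\ref{l:effect}, in $V[G_{\xi+1}]$ it satisfies one alternative of $\pstarc$ and one of $(*)_\oone$. The rest of the iteration is proper and adds no
countable sets, so these alternatives persist.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{axiom}]
Assume $\mathrm{FA}^+$ and let $I=I_i$ be a $P$-ideal on $\oone$. The axiom applies to $\Qb$ by Lemma~\ref{l:pliable}. If $I$ is solid, a filter meeting
the dense sets that make $X_i$ unbounded yields a club locally in $I$. Otherwise take $i'$ and $S$ as in the proof of Lemma~\ref{l:effect}(c), and a filter
that meets the dense sets $\{p:i'\in d_p,\ \gamma_p>\gamma\}$ and makes $X_{i'}\cap S$ stationary. This set is locally in $I_{i'}$ and orthogonal to
$I\cap I_{i'}$, hence orthogonal to $I$.

For consistency, assume $\ch$, and let $\kappa$ be supercompact with Laver function $f$. At stage $\xi<\kappa$, suppose that $f(\xi)$ consists of an
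ordinal $\beta<\kappa$ and a formula with ordinal parameters which, over $V_\beta$ of the current model, defines a pliable forcing notion. Then force
with that notion, and otherwise force trivially. This iteration is invariant, so it preserves $\ch$ by Theorem~\ref{iteration}.

The rest is Baumgartner's argument for $\mathrm{PFA}^+$. Let $Q$ be ordinal definable and pliable in $V[G_\kappa]$. By reflection it has a definition
of the above form over some rank initial segment. Take a supercompactness embedding $j$ such that $j(f)(\kappa)$ is this definition. Pliability is
decided in $H_{\theta(Q)^+}$ together with the set $H_{\theta(Q)}$, so if the target model is sufficiently closed then $j(P_\kappa)$ forces with $Q$ at stage $\kappa$.
The later stages preserve stationary sets. After lifting $j$, the image of the $Q$-generic filter generates a filter on $j(Q)$ that meets the images of
the given dense sets and interprets the image of the given name as a stationary set. Elementarity finishes the proof.
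\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}(a) and (b)]
A failure of $\psi$ gives $\vec z$, $\Sc$ and $\sigma^*$ as in \S\ref{s:tree}. By Lemmas~\ref{l:complete} and~\ref{l:alpha}, $\mathrm{DCFA}$ applies to
$R(\vec z,\Sc,\sigma^*)$, and by Lemma~\ref{l:point} it produces an uncountable chain. This proves (a).

For (b), first force $\ch$ and $2^{\aleph_1}=\aleph_2$. Then iterate for $\omega_2$ stages. At each stage the bookkeeping presents a triple $(\vec z,\Sc,\sigma^*)$,
and we force with $R(\vec z,\Sc,\sigma^*)$ if $T(\vec z,\Sc)$ has no uncountable chain. By Lemmas~\ref{l:complete} and~\ref{l:alpha} and
Facts~\ref{f:nnr} and~\ref{f:pic}, no reals are added and the $\aleph_2$-cc holds. The iterands have size at most $\aleph_2$, and each triple has hereditary
size $\aleph_1$. So the bookkeeping can be arranged to present every triple of the final model. The tree $T(\vec z,\Sc)$ is the same in all the models that
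contain $\vec z$ and $\Sc$. Hence the final model satisfies $\psi+\ch$.
\end{proof}

\end{document}
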